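# Kobayashi hyperbolicity of moduli of polarized manifolds with semi-ample canonical bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli stack of polarized compact Kähler manifolds with semi-ample canonical bundle is Kobayashi hyperbolic, in every dimension and every Kodaira dimension. This implies Deng's isotriviality conjecture and the pointed Shafarevich conjecture of Javanpeykar, Sun and Zuo. The proof uses Higgs fields to define a canonical norm on polarized infinitesimal deformations. We show that this norm is nondegenerate at every point and satisfies a Schwarz lemma whose constant depends only on the dimension.

## 1. Introduction

Complex spaces are reduced and Hausdorff. The unit disc $\Delta$ carries the metric $|dt|/(1-|t|^2)$. A complex space $V$ is *Kobayashi hyperbolic* if its Kobayashi pseudodistance $d_V$ separates points.

A *polarized manifold* $(X,\omega)$ is a connected compact complex manifold of dimension $n\ge1$ with a Kähler class $\omega\in H^2(X,\mathbb R)$. A *polarized family* is a proper smooth morphism $f:\mathcal X\to V$ with connected fibres, together with a section of $R^2f_*\mathbb R$ that is a Kähler class on every fibre. A relatively ample line bundle gives such a section.

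Let $\mathfrak M$ be the set of isomorphism classes of polarized manifolds with semi-ample canonical bundle. A *chain* from $x$ to $x'$ in $\mathfrak M$ consists of polarized families $\mathcal X^1,\dots,\mathcal X^r$ over $\Delta$ with fibres in $\mathfrak M$, and points $t_i\in\Delta$, such that
$$X^1_0\cong x,\qquad X^i_{t_i}\cong X^{i+1}_0,\qquad X^r_{t_r}\cong x'.$$
Its length is $\sum d_\Delta(0,t_i)$. The infimum $d_{\mathfrak M}(x,x')\in[0,\infty]$ of these lengths is the Kobayashi pseudodistance of the moduli stack.

### 1.1. Results

**Theorem A.**

1. *Let $f:\mathcal X\to V$ be a polarized family over a connected complex space, whose fibres have semi-ample canonical bundle. Suppose that no non-constant holomorphic map $\Delta\to V$ pulls $f$ back to a trivial family. Then $V$ is Kobayashi hyperbolic.*
2. *The moduli stack is Kobayashi hyperbolic: $d_{\mathfrak M}(x,x')>0$ whenever $x\ne x'$.*

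The hypothesis in (1) holds if the moduli map has finite fibres, or if the Kodaira–Spencer map is everywhere injective. The base may be singular and need not be algebraic.

**Corollary B.** *For any polarized family over a complex space $V$ whose fibres have semi-ample canonical bundle, $d_V(p,q)=0$ implies $X_p\cong X_q$. In particular, the family is isotrivial if $d_V\equiv0$.*

This proves the stronger form of Deng's conjecture [D2, Conjecture 1.4].

**Corollary C.** *Let $U$ be a complex quasi-projective variety carrying a smooth projective family $(\mathcal X,\mathcal L)\to U$, with $\mathcal L$ relatively ample and with connected fibres having semi-ample canonical bundle. Suppose that $u\mapsto (X_u,c_1(L_u))\in\mathfrak M$ has finite fibres. Then, for every smooth connected algebraic curve $\Gamma$ and all points $p\in\Gamma$ and $u\in U$, only finitely many morphisms $\Gamma\to U$ send $p$ to $u$.*

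This is the pointed Shafarevich conjecture [JSZ, Conjecture 1.5], with polarizations taken up to numerical equivalence as in Viehweg's moduli space. That reading is necessary. If line bundles are remembered up to isomorphism, a constant family of curves over $\operatorname{Pic}^d$, with the Poincaré bundle, is a trivial counterexample.

### 1.2. Previous results

Viehweg and Zuo [VZ2] proved Brody hyperbolicity, that is, the absence of entire curves, for moduli of canonically polarized manifolds. They asked about the semi-ample case. Popa, Taji and Wu [PTW] proved Brody hyperbolicity for minimal manifolds of general type, and Deng [D1, Theorem A] proved it for all projective manifolds with semi-ample canonical bundle.

For non-compact spaces, Kobayashi hyperbolicity is strictly stronger. To my knowledge, the best previous results are the following.

- **Canonically polarized or Ricci-flat fibres.** To and Yeung [TY1, TY2] proved Kobayashi hyperbolicity of smooth bases of effectively parametrized families. See also Berndtsson–Păun–Wang [BPW]. Schumacher [S2] and Deng [D2] obtained orbifold versions for canonically polarized moduli, and [D2] also treats Calabi–Yau moduli.
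- **Minimal fibres of general type.** Deng [D1, Theorem C] proved it for effectively parametrized families over quasi-projective manifolds.
- **Arbitrary semi-ample canonical bundle.** Deng [D1, Theorem B] proved that the base of a projective family of maximal variation is Kobayashi hyperbolic *modulo a proper Zariski closed subset*.
- **Pointed maps.** Finiteness was proved in [JSZ] when sufficiently many points of $\Gamma$ are marked. With one marked point, Javanpeykar, Lu, Sun and Zuo [JLSZ] proved it for $u$ *outside a proper Zariski closed subset*. They also showed that Kobayashi hyperbolicity and boundedness together imply pointed finiteness. The cases where $U$ is projective or has a quasi-finite period map were known earlier; see [JSZ].

Theorem A and Corollary C remove these exceptional sets when the moduli map is quasi-finite. In particular, they cover all intermediate Kodaira dimensions $0<\kappa<n$.

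### 1.3. Method

We follow the idea used by David and Hertling [DH] for $F$-manifolds. They start from a Higgs field $C$ satisfying the $tt^*$ equation, and a primitive section $\zeta$ for which $v\mapsto C_v\zeta$ is an isomorphism. From these they obtain a canonical metric on the base, independent of $\zeta$. The commutator $[C,C^*]$ forces its curvature to be negative in nilpotent directions. For period maps this mechanism goes back to Griffiths and Schmid [GS].

In our setting each suitable pluricanonical form supplies a Higgs bundle and a primitive section. We remove the choice by taking a supremum.

Call $s\in H^0(X,K_X^m)$ *regular* if $m\ge2$ and $s$ vanishes transversally, possibly nowhere. Regular forms exist when $K_X$ is semi-ample, by Bertini's theorem. The root $\sigma=s^{1/m}$ is a holomorphic $n$-form on a cyclic cover $Y$ of $X$. A class $\xi\in H^1(X,T_X)$ gives a class $\xi\lrcorner\sigma\in H^{n-1,1}(Y)$, defined in Section 3. If $\xi\lrcorner\omega=0$ in $H^2(X,\mathcal O_X)$, put
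$$\|\xi\|=\sup_{m\ge2}\ \sup_{s\text{ regular}}\frac{\|\xi\lrcorner\sigma\|}{\|\sigma\|},$$
with Hodge norms on the right. Theorem A follows from two results.

**Theorem D (infinitesimal Torelli).** *Let $(X,\omega)$ be a polarized manifold with $K_X$ semi-ample, and let $s$ be any regular form. If $\xi\in H^1(X,T_X)$ satisfies $\xi\lrcorner\omega=0$ and $\xi\lrcorner\sigma=0$, then $\xi=0$.*

**Theorem E (Schwarz lemma).** *Let $\mathcal X\to\Delta$ be a polarized family of $n$-folds, with Kodaira–Spencer classes $\xi_t$. Whenever $X_t$ carries a regular form,*
$$\|\xi_t\|^2\le\frac{n(n+1)}{2}\cdot\frac1{(1-|t|^2)^2}.$$

Cyclic covers and iterated Higgs fields were introduced into this subject by Viehweg and Zuo [VZ1, VZ2]. Balancing the iterates against each other is an idea from [TY1, S2, BPW, D1], and related maximum principles for nilpotent Higgs fields appear in [Li]. For fibres of general type, the injectivity in Theorem D follows from Bogomolov–Sommese vanishing [PTW, D1].

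There are two new steps. In Theorem D, hard Lefschetz replaces that vanishing theorem, which fails when $K_X$ is not big. In Theorem E, the maximum principle is applied over all pluricanonical forms at once. This needs neither a compactification nor positivity of direct images.

## 2. Quoted results

**(Q1) Hodge theory** (see [Vo, Chapters 6, 9, 10]). Let $Y$ be a compact Kähler $n$-fold, possibly disconnected. For $\beta\in H^{p,q}(Y)$ with $p+q=n$, put $\|\beta\|^2=|\int_Y\beta\wedge\bar\beta|$. This is a hermitian norm on the primitive part $P^{p,q}$.

For a polarized family over a disc, the Gauss–Manin connection on $\bigoplus P^{p,q}$ decomposes as
$$\nabla=D+C\,dt+C^*d\bar t.$$
Here $D$ is the Chern connection of the Hodge bundles. The map $C:P^{p,q}\to P^{p-1,q+1}$ is holomorphic and, up to sign, is contraction with the Kodaira–Spencer class. Flatness of $\nabla$ gives the $tt^*$ equation
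$$[D_t,D_{\bar t}]=-[C,C^*].\tag{1}$$
The Kodaira–Spencer class of a polarized family satisfies $\xi\lrcorner\omega=0$. By Kodaira–Spencer stability, the fibres locally carry a smooth family of Kähler forms.

**(Q2) Extension of pluricanonical forms** (Levine [Le]). In a smooth family of compact Kähler manifolds over a manifold, suppose $X_0$ carries a regular $m$-canonical form. Then $h^0(X_b,K_{X_b}^m)$ is constant near $0$. Hence every $m$-canonical form on $X_0$ extends holomorphically to nearby fibres.

**(Q3) Polarized Kuranishi families** ([Ku]; see [F, S1]). Every polarized manifold $X$ is the central fibre of a polarized family $\mathcal K\to S$, with $0\in S\subset\mathbb C^N$ a locally closed analytic set, such that:

- the Kodaira–Spencer map $\rho_0:T_0S\to H^1(X,T_X)$ is injective on the Zariski tangent space;
- any polarized family whose fibre at $p$ is isomorphic to $\mathcal K_b$ is, near $p$, the pull-back of $\mathcal K$ by a holomorphic map sending $p$ to $b$.

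One takes for $S$ a small neighbourhood of $0$ in the reduced locus of the Kuranishi space where $\omega$ stays of type $(1,1)$.

**(Q4) Moduli space** (Fujiki [F], Schumacher [S1]). The isomorphism classes of non-uniruled polarized manifolds form a Hausdorff complex space $\mathfrak M'\supset\mathfrak M$. Moduli maps of polarized families are holomorphic. The moduli map $\nu:S\to\mathfrak M'$ of (Q3) sends neighbourhoods of $0$ onto neighbourhoods of $\nu(0)$.

**(Q5) Boundedness** ([VZ1, Theorem 6.2], as stated in [JLSZ, Theorem 1.4]). Let $U$ be a quasi-projective variety carrying a smooth projective family with semi-ample canonical bundles and generically injective Kodaira–Spencer map. There is a proper closed subset $\Sigma\subset U$ such that $\operatorname{Hom}(\Gamma,U)\setminus\operatorname{Hom}(\Gamma,\Sigma)$ is of finite type for every smooth algebraic curve $\Gamma$.

We use (Q4) only for Theorem A(2) and Corollary B, and (Q5) only for Corollary C.

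## 3. The Higgs bundle of a pluricanonical form

### 3.1. The cyclic cover

Let $s$ be a regular $m$-canonical form on $(X,\omega)$, with zero divisor $H$. Write $K=K_X$ and set
$$Y=\{\alpha\in K:\alpha^m=s\},\qquad \pi:Y\to X.$$
For a local frame $e$ of $K$, write $\alpha=ye$. Near $H$, choose coordinates with $s=x_1e^m$. Then $Y$ is given by $y^m=x_1$ and has coordinates $(y,x_2,\dots,x_n)$. So $Y$ is a compact manifold, possibly disconnected, with smooth ramification divisor $R=\{y=0\}$.

The forms $y\,\pi^*e$ glue to a holomorphic $n$-form $\sigma$ on $Y$, and
$$\|\sigma\|^2=m\int_X|s|^{2/m}.\tag{2}$$

Fix a hermitian metric on $K$. For a Kähler form $\eta$ on $X$, put
$$\eta_\varepsilon=\pi^*\eta+\varepsilon\, i\partial\bar\partial|\alpha|^2.\tag{3}$$
The form $\pi^*\eta$ degenerates only along $R$, in the direction $\partial_y$, and $i\partial\bar\partial|\alpha|^2$ is positive in that direction. So $\eta_\varepsilon$ is Kähler for small $\varepsilon>0$. In particular $\pi^*\omega$ is a Kähler class, and we use it to polarize $Y$.

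The $m$-th roots of unity act on $Y$ by $y\mapsto\zeta y$. A subscript $\chi$ denotes the eigenspace on which $\zeta^*=\zeta$. Since $m\,dy=y\,dx_1/x_1$, the map $\beta\otimes e^{-1}\mapsto y\,\pi^*\beta$ is an isomorphism
$$\Omega^p_X(\log H)\otimes K^{-1}\cong(\pi_*\Omega_Y^p)_\chi$$
(see [EV, §3]). As $\pi$ is finite,
$$H^q(X,\Omega^p_X(\log H)\otimes K^{-1})\cong H^{p,q}(Y)_\chi.\tag{4}$$
For $(p,q)=(n,0)$ this says
$$H^{n,0}(Y)_\chi=\{(u/s)\,\sigma:u\in H^0(X,K^m)\}.\tag{5}$$

Let $\xi\in H^1(X,T_X)$ have Dolbeault representative $\mu$. The form $((\mu\lrcorner)^ke)\otimes e^{-1}$ is globally defined and $\bar\partial$-closed. Its class in $H^k(X,\Omega_X^{n-k}\otimes K^{-1})$ is a cup power of $\xi$, so it does not depend on $\mu$. Define
$$\xi^k\lrcorner\sigma=\big[\,y\,\pi^*((\mu\lrcorner)^ke)\,\big]\in H^{n-k,k}(Y)_\chi.\tag{6}$$

Under $T_X\cong\Omega_X^{n-1}\otimes K^{-1}$, the class $\omega\cup\xi\in H^2(X,\Omega^n_X\otimes K^{-1})=H^2(X,\mathcal O_X)$ equals $\pm\xi\lrcorner\omega$. Thus $\xi\lrcorner\sigma$ is primitive when $\xi\lrcorner\omega=0$.

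The next bound is independent of $s$. It will let $H$ approach a singular divisor.

**Lemma 1.** *Let $\eta$ be any Kähler form on $X$, and let $M=\sup_X|\mu|_\eta$. There is a constant $A_n$, depending only on $n$, such that*
$$\|\xi^k\lrcorner\sigma\|^2\le A_nM^{2k}\|\sigma\|^2\qquad(0\le k\le n).$$

*Proof.* Let $\beta$ be the form in (6), and fix $\varepsilon_0>0$ with $\eta_{\varepsilon_0}$ Kähler. For $0<\varepsilon\le\varepsilon_0/2$,
$$\eta_\varepsilon=(1-\varepsilon/\varepsilon_0)\pi^*\eta+(\varepsilon/\varepsilon_0)\eta_{\varepsilon_0}\ge\tfrac12\pi^*\eta.$$
Hence, on $Y\setminus R$,
$$|\beta|^2_{\eta_\varepsilon}\le2^n|\beta|^2_{\pi^*\eta}\le A_nM^{2k}h,\qquad h=|y|^2\,\pi^*|e|_\eta^2.$$
The function $h$ is continuous on all of $Y$.

Let $\beta_\varepsilon$ be the $\eta_\varepsilon$-harmonic representative of $[\beta]$. It minimizes the $L^2$ norm in its Dolbeault class, so
$$\Big|\int_Y\beta_\varepsilon\wedge\bar\beta_\varepsilon\Big|\le\int_Y|\beta_\varepsilon|^2_{\eta_\varepsilon}dV_{\eta_\varepsilon}\le A_nM^{2k}\int_Yh\,dV_{\eta_\varepsilon}.$$
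The left side is $\|\xi^k\lrcorner\sigma\|^2$. As $\varepsilon\to0$, the last integral tends to $\|\sigma\|^2$. ∎

### 3.2. Families

Let $\mathcal X$ be a polarized family over a small disc, and let $s(t)$ be a holomorphic family of regular forms. The covers $Y_t$ form a smooth family $\mathcal Y$, polarized by $\pi^*\omega$. We apply (Q1) to $\mathcal Y$. The form $\sigma$ is a holomorphic section of $P^{n,0}$.

**Lemma 2.** *We have $C^k\sigma=\pm\,\xi_t^k\lrcorner\sigma$, where $\xi_t$ is the Kodaira–Spencer class of $\mathcal X$. In particular, $C^k\sigma$ at $t$ depends on $s(t)$ but not on its derivatives.*

*Proof.* The zero divisor $\mathcal H\subset\mathcal X$ is smooth over the disc. By a partition of unity, $\partial_t$ lifts to a smooth section $v$ of $T_{\mathcal X}(-\log\mathcal H)$. Since $x_1\partial_{x_1}$ lifts to $\frac1my\partial_y$, the field $v$ lifts to a smooth vector field $\tilde v$ on $\mathcal Y$.

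The forms $\mu=\bar\partial v|_{X_t}$ and $\tilde\mu=\bar\partial\tilde v|_{Y_t}$ represent the two Kodaira–Spencer classes. They correspond under $\pi$ away from $R$. Therefore
$$(\tilde\mu\lrcorner)^k\sigma=y\,\pi^*((\mu\lrcorner)^ke)$$
away from $R$, and everywhere by continuity. Now apply (Q1). ∎

**Lemma 3.** *Every regular form $s_0$ on $X_{t_0}$ has a local holomorphic extension for which $D_t\sigma=0$ at $t_0$.*

*Proof.* By (Q2), choose some extension $s(t)$. It is regular near $t_0$. The roots of unity act by automorphisms of the variation of Hodge structure, so $D_t\sigma(t_0)\in H^{n,0}(Y_{t_0})_\chi$. By (5),
$$D_t\sigma(t_0)=-\frac{u_0}{ms_0}\,\sigma$$
for some $m$-canonical form $u_0$. Extend $u_0$ to $u(t)$ by (Q2), and consider the two-parameter family $s(t)+\tau u(t)$. We claim that at $(t_0,0)$,
$$\nabla_\tau\sigma=\frac{u_0}{ms_0}\,\sigma.\tag{7}$$

Write $Y=Y_{t_0}$. A compact cycle in $Y\setminus R$ can be transported, for small $\tau$, keeping its projection to $X_{t_0}$ fixed. The period of $\sigma$ on the transported cycle is the integral of $(1+\tau u_0/s_0)^{1/m}\sigma$ on the original cycle. Differentiating shows that the two sides of (7) agree in $H^n(Y\setminus R,\mathbb C)$.

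Their difference therefore lies in the image of the Gysin map $H^{n-2}(R)\to H^n(Y)$. The roots of unity act trivially on this image. The difference also lies in the $\chi$-eigenspace, and $\chi$ is nontrivial because $m\ge2$. This proves (7).

The right side of (7) has type $(n,0)$, so it equals $D_\tau\sigma$. Hence $s(t)+(t-t_0)u(t)$ is the required extension. ∎

Put $a_k=\|C^k\sigma\|^2$. Then $a_0>0$ and $a_{n+1}=0$.

**Lemma 4.** *If $1\le k\le n$, then wherever $a_k>0$,*
$$\partial_t\partial_{\bar t}\log a_k\ge\frac{a_k}{a_{k-1}}-\frac{a_{k+1}}{a_k}.$$
*At a point where $D_t\sigma=0$, we have $\partial_t\partial_{\bar t}\log a_0=-a_1/a_0$.*

*Proof.* For a nonvanishing holomorphic section $\beta$ of a Hodge bundle, (1) gives $D_{\bar t}D_t\beta=[C,C^*]\beta$. Thus
$$\partial_t\partial_{\bar t}\log\|\beta\|^2=\frac{\|D_t\beta\|^2\|\beta\|^2-|\langle D_t\beta,\beta\rangle|^2}{\|\beta\|^4}+\frac{\|C^*\beta\|^2-\|C\beta\|^2}{\|\beta\|^2}.$$
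The first term is nonnegative. For $\beta=C^k\sigma$ we have $\langle C^*\beta,C^{k-1}\sigma\rangle=a_k$, so $\|C^*\beta\|^2\ge a_k^2/a_{k-1}$. This proves the inequality. For the equality, take $\beta=\sigma$ and use $C^*\sigma=0$. ∎

## 4. Proof of Theorem D

Put
$$\mathcal A^p=\Omega_X^p\otimes K^{-1},\qquad \mathcal B^p=\Omega_X^p(\log H)\otimes K^{-1},\qquad \mathcal Q^p=\Omega_H^{p-1}\otimes K^{-1}|_H.$$
The residue sequences $0\to\mathcal A^p\to\mathcal B^p\to\mathcal Q^p\to0$ are exact. Cup product with $\omega$ gives a diagram with exact rows, commutative up to sign:
$$
\begin{array}{ccccccc}
H^0(\mathcal B^{n-1})&\xrightarrow{\rm res}&H^0(\mathcal Q^{n-1})&\xrightarrow{\ \partial\ }&H^1(\mathcal A^{n-1})&\longrightarrow&H^1(\mathcal B^{n-1})\\
\downarrow{\scriptstyle L_1}&&\downarrow{\scriptstyle L_2}&&\downarrow{\scriptstyle L_3}&&\\
H^1(\mathcal B^{n})&\xrightarrow{\rm res}&H^1(\mathcal Q^{n})&\xrightarrow{\ \partial\ }&H^2(\mathcal A^{n}).&&
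\end{array}
$$
Regard $\xi$ as an element of $H^1(\mathcal A^{n-1})$. The hypothesis $\xi\lrcorner\omega=0$ says that $L_3\xi=0$. By (4), the hypothesis $\xi\lrcorner\sigma=0$ says that $\xi$ maps to zero in $H^1(\mathcal B^{n-1})$. Hence $\xi=\partial u$ for some $u\in H^0(\mathcal Q^{n-1})$.

If $H=\emptyset$ or $n=1$, then $\mathcal Q^{n-1}=0$ and we are done. Assume otherwise.

*The map $L_1$ is surjective.* By (4), it is the $\chi$-part of the hard Lefschetz isomorphism $H^{n-1,0}(Y)\to H^{n,1}(Y)$.

*The map $L_2$ is injective.* Since $K$ is semi-ample, some $K^\ell|_H$ with $\ell\ge2$ has a section that vanishes transversally. Let $\varpi:H'\to H$ be the associated cyclic cover. It is a compact manifold of pure dimension $n-1$, and $\varpi^*\omega$ is a Kähler class by the argument for (3).

Pull-back followed by multiplication with the tautological section of $\varpi^*(K|_H)$ defines maps
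$$H^q(H,\Omega^p_H\otimes K^{-1}|_H)\longrightarrow H^{p,q}(H').$$
These commute with cup product by $\omega$. They are injective for $q=0$, since the tautological section is nonzero on a dense open set. Hard Lefschetz on $H'$ says that $H^{n-2,0}(H')\to H^{n-1,1}(H')$ is injective. So $L_2$ is injective.

Now $\partial L_2u=\pm L_3\xi=0$, so $L_2u$ lies in the image of $\rm res$. By surjectivity of $L_1$, there is $v\in H^0(\mathcal B^{n-1})$ with $L_2u=L_2\operatorname{res}v$. By injectivity of $L_2$, we get $u=\operatorname{res}v$. Therefore $\xi=\partial u=0$. ∎

## 5. Proof of Theorem E

Using an automorphism of $\Delta$, we may take $t=0$. Pulling back by $t\mapsto rt$ and letting $r\uparrow1$ at the end, we may assume that the family $f$ is defined over a larger disc $\Delta'\supset\overline\Delta$.

Fix a regular $m$-canonical form $s_0$ on $X_0$. We must show that $a_1/a_0\le n(n+1)/2$ for this form.

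**Step 1: the space of all $m$-canonical forms.** The sheaf $f_*K^m_{\mathcal X/\Delta'}$ is coherent and torsion-free on a disc, hence free. Choose a basis $s_1,\dots,s_N$, and put
$$s_{t,z}=\sum_i z_is_i|_{X_t}\qquad(z\in\mathbb C^N).$$
A section vanishing on $X_{t_0}$ is divisible by $t-t_0$. So $z\mapsto s_{t,z}$ is injective for every $t$. By (Q2), $s_0=s_{0,z^0}$ for some $z^0$.

Let $Z\subset\Delta'\times\mathbb C^N$ be the set where $s_{t,z}$ is not regular. It is the proper image of the analytic subset of $\mathcal X\times\mathbb C^N$ where the form and its fibrewise differential both vanish. So $Z$ is analytic.

By Cartan's Theorem A, some holomorphic function vanishes on $Z$ but not at $(0,z^0)$. Since $Z$ is invariant under scaling $z$, each homogeneous component of this function vanishes on $Z$. Choose a component $\delta(t,z)$, of degree $d$ in $z$, with $\delta(0,z^0)\ne0$.

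Formula (2) extends $a_0$ to a positive continuous function on $\Delta'\times(\mathbb C^N\setminus0)$, with $a_0(t,cz)=|c|^{2/m}a_0(t,z)$. Therefore
$$w=|\delta|^2/a_0^{md}$$
is a continuous function on $\overline\Delta\times\mathbb P^{N-1}$. It vanishes at the non-regular forms and is positive at $(0,[z^0])$. Rescale $\delta$ so that $w\le1$.

On $\{w>0\}$ put
$$q_k=\frac{\|\xi_t^k\lrcorner\sigma\|^2}{\|\sigma\|^2}.$$
These functions are unchanged by scaling $s$. They are smooth, because the cyclic covers form a smooth family outside $Z$. By Lemma 2, they equal $a_k/a_0$ along any holomorphic section $t\mapsto(t,z(t))$.

Locally in $t$ we can choose smooth families of Kähler forms and of representatives of $\xi_t$. Lemma 1 and compactness of $\overline\Delta$ then show that every $q_k$ is **bounded** on $\{w>0\}$.

**Step 2: the comparison functions.** Define
$$r_1=\frac{n(n+1)}2,\qquad r_k=n(n+1)-k(k-1)\quad(2\le k\le n+1).$$
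Then $r_1,\dots,r_n>0$ and $r_{n+1}=0$, and
$$2r_1-r_2=2,\qquad r_k-r_{k+1}=2k\quad(2\le k\le n).\tag{8}$$
Put $c_0=1$ and $c_k=r_1\cdots r_k$. Let $\lambda=(1-|t|^2)^{-2}$, so that $\partial_t\partial_{\bar t}\log\lambda=2\lambda$.

For $\varepsilon>0$ and $1\le k\le n$, set
$$\Phi_k=(1-|t|^2)^2\,w^\varepsilon\,(q_k/c_k)^{1/k},$$
extended by zero where $w=0$. Since $q_k$ is bounded, $\Phi_k$ is continuous on the compact space $\overline\Delta\times\mathbb P^{N-1}$. We claim that $\Phi_k\le1$ for all $k$.

**Step 3: the maximum principle.** Take the maximum over all indices and all points. Suppose it is positive and is attained by $\Phi_k$ at $(t_1,[z^1])$. Then $|t_1|<1$, and $w>0$ and $q_k>0$ there.

At this point put $B=(q_k/c_k)^{1/k}/\lambda$. Maximality over the index gives
$$q_j\le c_j(B\lambda)^j\qquad(0\le j\le n+1),$$
with equality for $j=0$ and $j=k$. Hence
$$\frac{q_k}{q_{k-1}}\ge r_kB\lambda,\qquad\frac{q_{k+1}}{q_k}\le r_{k+1}B\lambda.\tag{9}$$

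By Lemma 3, choose a holomorphic germ $z(t)$ with $z(t_1)=z^1$ for which $D_t\sigma(t_1)=0$. Restrict all functions to $t\mapsto(t,z(t))$. The function $\log|\delta|^2$ is harmonic there. So Lemma 4 gives, at $t_1$,
$$\partial_t\partial_{\bar t}\log w=md\,q_1\ge0,\qquad
\partial_t\partial_{\bar t}\log q_k\ge q_1+\frac{q_k}{q_{k-1}}-\frac{q_{k+1}}{q_k}.$$
Since $\log\Phi_k$ has a maximum at $t_1$,
$$0\ge k\,\partial_t\partial_{\bar t}\log\Phi_k\ge-2k\lambda+q_1+\frac{q_k}{q_{k-1}}-\frac{q_{k+1}}{q_k}.\tag{10}$$

If $k=1$, then (9) and (10) give $2\ge(2r_1-r_2)B$. If $k\ge2$, we drop the term $q_1\ge0$ and get $2k\ge(r_k-r_{k+1})B$. In both cases (8) gives $B\le1$. The maximum is $w^\varepsilon B\le1$, which proves the claim.

Finally, $\Phi_1(0,[z^0])\le1$ reads
$$w(0,[z^0])^\varepsilon\,q_1(0,[z^0])\le\frac{n(n+1)}2.$$
Let $\varepsilon\to0$. Since $m$ and $s_0$ were arbitrary, the theorem follows. ∎

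*Remark.* For curves of genus at least two and $m=2$, pairing $\xi\lrcorner\sigma$ with $\sigma$ gives $\|\xi\|\ge|\int_X\mu s|/\int_X|s|$. So Theorem E contains Royden's inequality between the Teichmüller and Kobayashi metrics [R], with the sharp constant. We do not claim that the constant is sharp for $n\ge2$.

## 6. Hyperbolicity and finiteness

Kuranishi spaces can be singular. We first make the nondegeneracy in Theorem D locally uniform.

**Lemma 5.** *Let $K_X$ be semi-ample, and let $\mathcal K\to S\subset\mathbb C^N$ be as in (Q3). After shrinking $S$, there is $c>0$ such that every holomorphic germ $\gamma:(\mathbb C,0)\to S$ satisfies*
$$\|\rho_{\gamma(0)}(\gamma'(0))\|\ge c\,|\gamma'(0)|.$$

*Proof.* Suppose not. Then there are points $b_j\to0$, and unit vectors $v_j$ tangent to holomorphic germs at $b_j$, with $\|\rho_{b_j}(v_j)\|\to0$. By (Q1), $\rho_{b_j}(v_j)\lrcorner\omega=0$.

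The Zariski tangent spaces form a closed analytic subset $T\subset S\times\mathbb C^N$. Let $\tilde T\to T$ be a resolution of singularities. By properness, after passing to a subsequence, the points $(b_j,v_j)$ have lifts $p_j$ converging to a point $p_\infty$. This point lies over some $(0,v)$ with $|v|=1$.

Pull $\mathcal K$ back to the manifold $\tilde T$. For $p\in\tilde T$ over $(b,v')$, put $\xi_p=\rho_b(v')$. This class is represented by the Čech cocycle obtained by differentiating the transition functions of $\mathcal K$ in the direction $v'$. The cocycle depends holomorphically on $p$.

Choose a regular form on $X$ and extend it near $p_\infty$ by (Q2). Then $\xi_p\lrcorner\omega$ and $\xi_p\lrcorner\sigma$ are continuous sections of Hodge bundles.

The first section vanishes at every $p_j$, hence at $p_\infty$. So $\xi_{p_\infty}\lrcorner\sigma$ is primitive. Moreover,
$$\|\xi_{p_j}\lrcorner\sigma\|\le\|\xi_{p_j}\|\,\|\sigma\|\longrightarrow0,$$
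so $\xi_{p_\infty}\lrcorner\sigma=0$. Theorem D gives $\rho_0(v)=0$, which contradicts (Q3). ∎

Write $\kappa_n=\sqrt{n(n+1)/2}$.

**Proof of Theorem A(1).** Let $p\ne q$ in $V$. Take $S$ and $c$ from Lemma 5 for the fibre $X_p$. Near $p$, the family is pulled back from $\mathcal K$ by a map $\phi$ with $\phi(p)=0$.

The point $p$ is isolated in the analytic set $\phi^{-1}(0)$. Otherwise that set would contain the image of a non-constant disc, over which the family is trivial. We can therefore choose an open neighbourhood $W$ of $p$, relatively compact in the domain of $\phi$, such that $q\notin\overline W$ and $|\phi|\ge r>0$ on $\partial W$.

Let $\gamma:\Delta\to V$ be any holomorphic map. Apply Theorem E to $\gamma^*\mathcal X$, which is a family over the whole disc. Together with Lemma 5, this gives
$$|(\phi\circ\gamma)'(t)|\le\frac{\kappa_n}{c\,(1-|t|^2)}\qquad\text{whenever }\gamma(t)\in W.\tag{11}$$

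A chain of holomorphic discs from $p$ to $q$ gives a path in $V$, made of images of Poincaré geodesic segments. Follow this path until it first meets $\partial W$. The image of this part under $\phi$ has Euclidean length at least $r$. By (11), the chain has length at least $cr/\kappa_n$. Hence $d_V(p,q)>0$. ∎

**Proof of Theorem A(2).** Let $x\ne x'$ in $\mathfrak M$. Take $S$ and $c$ from Lemma 5 for $x$, and let $\nu:S\to\mathfrak M'$ be the moduli map. Choose a holomorphic embedding $g$ of a neighbourhood of $x$ in $\mathfrak M'$ into a Euclidean space, with $g(x)=0$.

After shrinking $S$, the map $g\circ\nu$ is the restriction of a holomorphic map with derivative bounded by some $M$. By (Q4), there is an open neighbourhood $W\subset\nu(S)$ of $x$, relatively compact in the domain of $g$, with $x'\notin\overline W$. Then $|g|\ge r>0$ on $\partial W$.

Let $\gamma:\Delta\to\mathfrak M'$ be the moduli map of a polarized family. If $\gamma(t)\in W$, then by (Q3) the family is pulled back from $S$ near $t$. Lemma 5 and Theorem E give
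$$|(g\circ\gamma)'(t)|\le\frac{M\kappa_n}{c\,(1-|t|^2)}.$$
The path argument used in part (1) now gives $d_{\mathfrak M}(x,x')\ge cr/(M\kappa_n)>0$. ∎

**Proof of Corollary B.** Pulling the family back along a chain of discs in $V$ gives a chain in $\mathfrak M$ of the same length. So $d_{\mathfrak M}([X_p],[X_q])\le d_V(p,q)$, and Theorem A(2) applies. ∎

**Proof of Corollary C.** By Theorem A(1), $U$ is Kobayashi hyperbolic. The rest of the argument is that of [JLSZ, Theorem D], which we recall.

On every subvariety of $U$, the Kodaira–Spencer map is generically injective. Otherwise a local vector field in its kernel would integrate to a non-constant disc over which the family is trivial. So (Q5) and Noetherian induction show that $\operatorname{Hom}(\Gamma,U)$ is of finite type.

Suppose the closed subset of maps sending $p$ to $u$ is infinite. Then it contains an irreducible algebraic curve $T$. Let $F:\Gamma\times T\to U$ be the evaluation map.

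Choose a neighbourhood $W$ of $u$ that embeds holomorphically in a bounded subset of a Euclidean space. Since $U$ is hyperbolic, $d_U$ induces its topology, by Barth's theorem (see [Ko]). Holomorphic maps decrease Kobayashi distances. So there is a neighbourhood $\Gamma_0$ of $p$ with $F(\Gamma_0\times T)\subset W$.

For each $p'\in\Gamma_0$, the map $F(p',\cdot)$ is given by bounded holomorphic functions on the algebraic curve $T$, so it is constant. All the maps parametrized by $T$ thus agree on $\Gamma_0$, and hence on $\Gamma$. This contradicts $\dim T=1$. ∎

## References

- [BPW] B. Berndtsson, M. Păun, X. Wang, *Algebraic fiber spaces and curvature of higher direct images*, J. Inst. Math. Jussieu 21 (2022).
- [DH] L. David, C. Hertling, *Hermitian metrics on F-manifolds*, arXiv preprint (2015).
- [D1] Y. Deng, *On the hyperbolicity of base spaces for maximally variational families of smooth projective varieties*, with an appendix by D. Abramovich, arXiv:1806.01666.
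- [D2] Y. Deng, *Hyperbolicity of coarse moduli spaces and isotriviality for certain families*, arXiv:1908.08372.
- [EV] H. Esnault, E. Viehweg, *Lectures on Vanishing Theorems*, Birkhäuser, 1992.
- [F] A. Fujiki, *Coarse moduli space for polarized compact Kähler manifolds*, Publ. RIMS 20 (1984), 977–1005.
- [GS] P. Griffiths, W. Schmid, *Locally homogeneous complex manifolds*, Acta Math. 123 (1969).
- [JLSZ] A. Javanpeykar, S. Lu, R. Sun, K. Zuo, *Finiteness of pointed maps to moduli spaces of polarized varieties*, arXiv:2310.06784.
- [JSZ] A. Javanpeykar, R. Sun, K. Zuo, *The Shafarevich conjecture revisited: finiteness of pointed families of polarized varieties*, arXiv:2005.05933.
- [Ko] S. Kobayashi, *Hyperbolic Complex Spaces*, Springer, 1998.
- [Ku] M. Kuranishi, *On the locally complete families of complex analytic structures*, Ann. of Math. 75 (1962).
- [Le] M. Levine, *Pluri-canonical divisors on Kähler manifolds*, Invent. Math. 74 (1983), 293–303.
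- [Li] Q. Li, *Nilpotent Higgs bundles and the Hodge metric on the Calabi–Yau moduli*, arXiv preprint (2020).
- [PTW] M. Popa, B. Taji, L. Wu, *Brody hyperbolicity of base spaces of certain families of varieties*, Algebra Number Theory 13 (2019).
- [R] H. Royden, *Automorphisms and isometries of Teichmüller space*, Ann. of Math. Studies 66 (1971).
- [S1] G. Schumacher, *Moduli of polarized Kähler manifolds*, Math. Ann. 269 (1984).
- [S2] G. Schumacher, *Moduli of canonically polarized manifolds, higher order Kodaira–Spencer maps, and an analogy to Calabi–Yau manifolds*, arXiv:1702.07628.
- [TY1] W.-K. To, S.-K. Yeung, *Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds*, Ann. of Math. 181 (2015).
- [TY2] W.-K. To, S.-K. Yeung, *Augmented Weil–Petersson metrics on moduli spaces of polarized Ricci-flat Kähler manifolds and orbifolds*, Asian J. Math. 22 (2018).
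- [VZ1] E. Viehweg, K. Zuo, *Base spaces of non-isotrivial families of smooth minimal models*, in Complex Geometry (Göttingen, 2000), Springer, 2002, 279–328.
- [VZ2] E. Viehweg, K. Zuo, *On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds*, Duke Math. J. 118 (2003), 103–150.
- [Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry I*, Cambridge University Press, 2002.
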